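\documentclass[twoside,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{sectsty}
\sectionfont{\centering}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Ox}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\frakX}{\mathfrak{X}}
\newcommand{\frakY}{\mathfrak{Y}}
\newcommand{\ra}{\rightarrow}
\newcommand{\op}{\operatorname}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dR}{\mathrm{dR}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{parag}[subsection]{}
\numberwithin{equation}{subsection}

\title{Hodge Cohomology of Torsion Line Bundles\\ in Positive Characteristic}
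\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $d\le p$ over a perfect field of characteristic $p,$ which lifts modulo $p^2,$ and let $L$ be a line bundle with $L^n\simeq\Ox_X.$ Pink and R\"ossler conjectured that the Hodge cohomology groups of $L$ and of $L^a$ have the same dimension for every $a$ prime to $n.$ We disprove this conjecture: it fails for surfaces whenever $a$ lies outside the decomposition group at $p$ in $(\Z/n\Z)^{\times}.$ For $a$ in the decomposition group, we prove the equality if $p>2d$ and $p^2\nmid n,$ and for all $n$ if $p>2d+1$ and $X$ lifts to the Witt vectors together with the $n$-torsion bundle $L.$ For $n=p>2d,$ this removes the ordinarity hypothesis from a theorem of Esnault and Ogus. The main step is to show that, for $p>2d$ and any global $1$-form $\omega,$ the complexes $(\Omega^{\bullet}_X,\dd+\omega\wedge)$ and $(\Omega^{\bullet}_X,\omega\wedge)$ have hypercohomology groups of the same dimension.
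\end{abstract}

\tableofcontents

\section{Introduction}

\begin{parag}
Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field $k.$ For a line bundle $L$ on $X$ and an integer $r,$ set
$$
h^r(L)=\sum_{i+j=r}\dim_kH^j\left(X,\Omega^i_X\otimes L\right).
$$
Suppose that $L^n\simeq\Ox_X$ and let $a$ be an integer prime to $n.$ This article is concerned with the equality
\begin{equation}\label{eqPR}
h^r(L^a)=h^r(L).
\end{equation}
Over the complex numbers, the two sides are the Betti numbers of two local systems which are conjugate under an automorphism of $\Q(\mu_n),$ so \eqref{eqPR} holds. Pink and R\"ossler \cite{PR} proved it algebraically, by reduction modulo primes, and used it to obtain an algebraic proof of the structure theorem for the cohomology jump loci of Green and Lazarsfeld \cite{GL}. They conjectured that \eqref{eqPR} also holds if $k$ has characteristic $p>0,$ provided that $X$ lifts to $W_2(k)$ and $d\le p$ (see \cite{PR} and the introduction of \cite{EO}).

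Two results in this direction are the closest to ours. First, the theorem of Deligne and Illusie \cite{DI} gives $h^r(L)\le h^r(L^p),$ hence \eqref{eqPR} when $n$ is prime to $p$ and $a$ is a power of $p$ \cite{PR}. Second, Esnault and Ogus proved the conjecture for $n=p$ when $X$ is ordinary in the sense of Bloch and Kato (\cite{EO} Theorem 7). We show that the conjecture is false, and we prove a corrected form of it when $p$ is larger than twice the dimension, with no ordinarity assumption.
\end{parag}

\begin{parag}\label{Dn}
From now on, $k$ has characteristic $p>0$ and $W$ is its ring of Witt vectors. Let $n'$ be the largest divisor of $n$ prime to $p.$ We denote by
$$
D_n\subset(\Z/n\Z)^{\times}
$$
the subgroup of classes which are congruent to a power of $p$ modulo $n'.$ It is the decomposition group at $p,$ that is, the Galois group of $\Q_p(\mu_n)$ over $\Q_p.$ If $n$ is a power of $p,$ it is the whole of $(\Z/n\Z)^{\times}.$ Our first result says that \eqref{eqPR} fails for every exponent outside $D_n.$
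\end{parag}

\begin{theorem}[\ref{thmcounter}]\label{introA}
Let $a\in(\Z/n\Z)^{\times}\setminus D_n$ and $d\ge2.$ There exist a smooth projective $W$-scheme $\frakX$ of relative dimension $d$ and a line bundle $\calL$ on $\frakX$ with $\calL^n\simeq\Ox_{\frakX},$ whose special fiber $(X,L)$ is connected and satisfies
$$
h^1(L)=1,\qquad h^1(L^a)=0.
$$
\end{theorem}

Such pairs $(n,a)$ exist for every $p.$ An example is $p=5,$ $n=4$ and $a=-1.$ For the exponents in $D_n,$ we prove the following two statements.

\begin{theorem}[\ref{thmorderp}]\label{introB}
Let $X$ be a smooth proper variety of dimension $d$ over $k$ which lifts to $W_2(k),$ and suppose that $p>2d.$ Let $L$ be a line bundle such that $L^n\simeq\Ox_X,$ where $p^2\nmid n.$ Then $h^r(L^a)=h^r(L)$ for all $r$ and all $a\in D_n.$
\end{theorem}

\begin{theorem}[\ref{thmWitt}]\label{introC}
Let $\frakX$ be a smooth proper $p$-adic formal $W$-scheme of relative dimension $d,$ and suppose that $p>2d+1.$ Let $\calL$ be a line bundle on $\frakX$ such that $\calL^n\simeq\Ox_{\frakX},$ where $n\ge 1$ is arbitrary. Then the special fiber $(X,L)$ satisfies $h^r(L^a)=h^r(L)$ for all $r$ and all $a\in D_n.$
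\end{theorem}

By \ref{introA}, the group $D_n$ cannot be enlarged in either theorem as soon as $d\ge2.$ Our positive results do not cover the whole range of the original conjecture. For $a\in D_n$ and $p\mid n,$ we do not decide \eqref{eqPR} when $p/2\le d\le p.$ Nor do we decide it when $p^2\mid n$ and the hypotheses of \ref{introC} fail.

\begin{parag}
Let us explain the proof of \ref{introB}. If $L^p\simeq\Ox_X,$ the canonical connection on the Frobenius pullback of $L$ has the form $\dd+\omega$ for a logarithmic $1$-form $\omega,$ and $h^r(L)$ is the dimension of its de Rham cohomology. Replacing $L$ by $L^a$ replaces $\omega$ by $a\omega.$ This reformulation is the one used in \cite{EO}. We prove that the dimension is unchanged when any global $1$-form is multiplied by any nonzero scalar, by comparing with a complex for which this is evident.
\end{parag}

\begin{theorem}[\ref{thmtwisted}]\label{introD}
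Let $X$ be as in \ref{introB}. Let $M$ be a line bundle of finite order prime to $p,$ with its natural connection $\nabla_M,$ and let $\omega\in H^0(X,\Omega^1_X).$ Then, for all $r,$
$$
\dim_kH^r\left(X,(\Omega^{\bullet}_X\otimes M,\ \nabla_M+\omega\wedge)\right)=\dim_kH^r\left(X,(\Omega^{\bullet}_X\otimes M,\ \omega\wedge)\right).
$$
\end{theorem}

\begin{parag}
The Cartier transform of Ogus and Vologodsky \cite{OV} compares Higgs and de Rham cohomology for nilpotent objects. It therefore applies to the connection $\dd+\lambda\omega$ only modulo a power of the parameter $\lambda.$ There is a second difficulty. Even for a logarithmic form $\omega,$ the corresponding Higgs bundle is in general not $(\Ox_X,\lambda\omega),$ because its underlying line bundle is deformed by a class in $H^1(X,\Ox_X).$

We get around the second difficulty by deforming in all the directions of $H^1_{\dR}(X)$ at once. The ideals defining the jumps of cohomology on the Higgs side and on the de Rham side are related in two ways: by Frobenius, and by passing to initial forms. A comparison of Hilbert functions then shows that they have the same restriction to $H^0(X,\Omega^1_X).$ This is done in section 5. The first difficulty is treated in section 6. The cohomology is computed by matrices whose entries have degree at most $d$ in $\lambda,$ and we deduce that the information obtained modulo $\lambda^{d+1}$ determines their rank at $\lambda=1.$

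The proof of \ref{introC}, given in section 7, is independent. We compare Hodge cohomology with the \'etale cohomology of the generic fiber, on which $D_n$ acts through the coefficients. The comparison holds only up to a power of $\zeta_p-1,$ but for $p>2d+1$ this error is too small to change a dimension over $k.$ Arguments of this kind were used for constant coefficients by Li \cite{Li} and Min \cite{Min}.
\end{parag}

\section{Notations and conventions}

\begin{parag}
We fix an algebraically closed field $k$ of characteristic $p>0$ and set $W=W(k).$ Theorems \ref{introB}, \ref{introC} and \ref{introD} over a perfect field follow by extension of scalars. Varieties are connected, and we assume that their dimension $d$ is positive. We write $F$ for the absolute Frobenius morphism and $\Omega^i$ for $\Omega^i_{X/k}.$ The letter $H$ denotes hypercohomology when it is applied to a complex.
\end{parag}

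\begin{parag}
We denote by $C$ the Cartier operator on closed forms, and by
$$
C^{-1}:\Omega^i\xrightarrow{\sim}\mathcal{H}^i(\Omega^{\bullet})
$$
the $p$-linear Cartier isomorphism. We have $C(\op{dlog}g)=\op{dlog}g$ for every unit $g.$ For a line bundle $L,$ the \emph{canonical connection} on $F^*L=L^p$ is the one for which the sections $F^*e$ are horizontal.
\end{parag}

\begin{parag}\label{natconn}
Let $X$ be a smooth proper variety and let $M$ be a line bundle with an isomorphism $M^m\simeq\Ox_X,$ where $p\nmid m.$ There is a unique connection $\nabla_M$ on $M$ which makes this isomorphism horizontal. It is integrable and depends only on $M.$ By uniqueness, $\nabla_{M^p}$ is the canonical connection on $F^*M.$ Note that $M^{p^s}\simeq M$ for some $s\ge1.$ For $\omega\in H^0(X,\Omega^1),$ we set
$$
\kappa^r(M,\omega)=\dim_kH^r\left(X,(\Omega^{\bullet}\otimes M,\ \omega\wedge)\right).
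$$
Multiplication by $c^i$ on $\Omega^i$ shows that $\kappa^r(M,c\omega)=\kappa^r(M,\omega)$ for $c\in k^{\times}.$
\end{parag}

\begin{parag}\label{jump}
Let $K$ be a perfect complex over a Noetherian ring $B$ and let $r$ and $b$ be integers. The \emph{jump ideal} $J^r_b(K)\subset B$ is defined locally as follows. Represent $K$ by a bounded complex $(K^{\bullet},\partial)$ of free modules of finite rank, and take the ideal generated by the minors of size $\op{rk}K^r-b+1$ of $\partial^{r-1}\oplus\partial^r.$ This ideal depends only on the isomorphism class of $K$ in the derived category and its formation commutes with base change. A maximal ideal $\mathfrak{q}$ contains it if and only if $\dim H^r(K\otimes^L_BB/\mathfrak{q})\ge b$ (\cite{BW} \S2).
\end{parag}

\section{The counterexamples}

We use the construction of Godeaux and Serre (\cite{Se} Proposition 15), which can be carried out over $W$ if one starts from a permutation representation.

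\begin{lemma}\label{lemGS}
Let $G$ be a finite group and $d\ge2.$ There exists a smooth complete intersection $\frakY$ of relative dimension $d$ in a projective space over $W,$ on which $G$ acts freely.
\end{lemma}

\begin{proof}
Let $P$ be the projective space of $W[G]^{\oplus(d+1)}.$ An element $g\neq1$ does not act as a scalar on $k[G],$ so the locus $Z\subset P_k$ of points with nontrivial stabilizer has codimension at least $d+1.$ Embed $P_k/G$ in a projective space by the invariant forms of a suitable degree. By Bertini's theorem, a general linear section of dimension $d$ avoids the image of $Z$ and is smooth. Its inverse image $Y\subset P_k$ is \'etale over it. Hence $Y$ is a smooth complete intersection, defined by invariant forms, on which $G$ acts freely.

Since $G$ permutes the monomials, an invariant form is a linear combination of orbit sums, so it lifts to an invariant form over $W.$ Let $\frakY\subset P$ be defined by such liftings. It is smooth over $W$ along $Y.$ Its nonsmooth locus and the fixed loci of the elements $g\ne1$ are closed and do not meet $Y.$ They are therefore empty, since $\frakY$ is proper over $W.$
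\end{proof}

\begin{theorem}\label{thmcounter}
Let $n\ge1$ and $d\ge2.$ There exist a smooth projective $W$-scheme $\frakX$ of relative dimension $d$ and a line bundle $\calL$ on $\frakX$ with $\calL^n\simeq\Ox_{\frakX},$ whose special fiber $(X,L)$ is connected and satisfies, for all $a\in(\Z/n\Z)^{\times},$
$$
h^1(L^a)=\begin{cases}1&\text{if }a\in D_n,\\0&\text{otherwise.}\end{cases}
$$
\end{theorem}

\begin{proof}
Let $\mu\subset k^{\times}$ be the group of $n'$-th roots of unity and let $\F_q=\F_p(\mu),$ with $q=p^f.$ Thus $f$ is the order of $p$ modulo $n'.$ Let $G=\F_q\rtimes\mu,$ where $\mu$ acts by multiplication, and let $\chi:G\ra\mu\ra W^{\times}$ be given by Teichm\"uller representatives. Take $\frakY$ as in \ref{lemGS}, with special fiber $Y,$ and set $\frakX=\frakY/G.$ Then $\frakX$ is smooth and projective over $W$ and $\frakY\ra\frakX$ is an \'etale Galois covering. The equivariant line bundle $\Ox_{\frakY}\otimes_WW(\chi)$ descends to a line bundle $\calL,$ and $\calL^{n'}\simeq\Ox_{\frakX}.$

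As $Y$ is a smooth complete intersection of dimension at least $2,$ we have $H^0(Y,\Ox_Y)=k$ and $H^1(Y,\Ox_Y)=H^0(Y,\Omega^1_Y)=0$ (\cite{De} 1.5). It follows that $H^0(X,\Omega^1\otimes L^a)=0$ and, by the Hochschild--Serre spectral sequence, that
$$
H^1(X,L^a)=H^1(G,k(\chi^a))=H^1(\F_q,k(\chi^a))^{\mu}.
$$
The second equality holds because the order of $\mu$ is prime to $p.$ The last group consists of the additive maps $\psi:\F_q\ra k$ such that $\psi(uz)=u^a\psi(z)$ for all $u\in\mu$ and $z\in\F_q.$ The maps $z\mapsto z^{p^j},$ for $0\le j<f,$ form a basis of the space of all additive maps. So the dimension of this group is the number of $j\in\{0,\hdots,f-1\}$ such that $p^j\equiv a \pmod{n'}.$
\end{proof}

\section{Exponential twists}

\begin{parag}\label{setup}
In sections 4, 5 and 6, $X$ is a smooth proper variety of dimension $d$ over $k,$ equipped with a lifting to $W_2(k),$ and we suppose that $p>2d.$ By (\cite{DI} 2.4), the Hodge to de Rham spectral sequence of $X$ degenerates. In particular, global $1$-forms are closed and we have an exact sequence
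\begin{equation}\label{eqHodge}
0\ra H^0(X,\Omega^1)\ra H^1_{\dR}(X)\ra H^1(X,\Ox_X)\ra0.
\end{equation}
We fix a finite affine open covering $(U_{\alpha})$ of $X,$ which we may refine so that it trivializes the finitely many line bundles under consideration. Let $Z^1$ be the space of \v{C}ech $1$-cocycles $u=(u_{\alpha\beta})$ with values in $\Ox_X.$ Let $Z^1_{\dR}$ be the space of pairs $(u,\eta),$ where $u\in Z^1$ and $\eta=(\eta_{\alpha})$ is a family of closed $1$-forms such that $\dd u_{\alpha\beta}=\eta_{\beta}-\eta_{\alpha}.$ Then $H^1_{\dR}(X)$ is the quotient of $Z^1_{\dR}$ by the pairs $(f_{\beta}-f_{\alpha},\dd f_{\alpha}).$ We identify a global $1$-form $\omega$ with the pair $(0,\omega).$
\end{parag}

\begin{parag}\label{exp}
Let $A$ be an $\F_p$-algebra and $\mathfrak{a}$ an ideal of $A$ such that $\mathfrak{a}^{d+1}=0.$ Tensor products with $A$ or $\mathfrak{a}$ are taken over $\F_p,$ and connections are $A$-linear. Since $d<p,$ the formula $\exp(f)=\sum_{i\le d}f^i/i!$ defines a homomorphism from $\Ox_X\otimes\mathfrak{a}$ to $(\Ox_X\otimes A)^{\times},$ and $\dd\exp(f)=\exp(f)\,\dd f.$

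For $u\in Z^1\otimes\mathfrak{a},$ we denote by $\op{Exp}(u)$ the invertible $\Ox_X\otimes A$-module with generators $e_{\alpha}$ over $U_{\alpha}$ and relations $e_{\beta}=\exp(u_{\alpha\beta})e_{\alpha}.$ For $v=(u,\eta)\in Z^1_{\dR}\otimes\mathfrak{a},$ we denote by $\op{Exp}(v)$ the same module with the integrable connection $\nabla e_{\alpha}=\eta_{\alpha}\otimes e_{\alpha}.$ Replacing $e_{\alpha}$ by $\exp(f_{\alpha})e_{\alpha}$ changes $v$ by a coboundary. So, up to isomorphism, $\op{Exp}(v)$ depends only on the class of $v$ in $H^1_{\dR}(X)\otimes\mathfrak{a},$ and similarly for $\op{Exp}(u).$
\end{parag}

\begin{parag}\label{phi}
Choose a lifting $F_{\alpha}$ of Frobenius on the lifting of each $U_{\alpha}.$ As in (\cite{DI} 2.1), dividing $\dd F_{\alpha}$ and $F_{\beta}^*-F_{\alpha}^*$ by $p$ gives $p$-linear maps
$$
\zeta_{\alpha}:\Omega^1_{U_{\alpha}}\ra\Omega^1_{U_{\alpha}},\qquad h_{\alpha\beta}:\Omega^1_{U_{\alpha\beta}}\ra\Ox_{U_{\alpha\beta}}.
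$$
The map $\zeta_{\alpha}$ takes values in closed forms and induces $C^{-1},$ and we have
$$
\zeta_{\beta}-\zeta_{\alpha}=\dd\circ h_{\alpha\beta},\qquad h_{\alpha\beta}+h_{\beta\gamma}=h_{\alpha\gamma}.
$$
We obtain a $p$-linear map
$$
\varphi:Z^1\oplus H^0(X,\Omega^1)\ra Z^1_{\dR},\qquad(u,\theta)\mapsto\left(u_{\alpha\beta}^p+h_{\alpha\beta}(\theta),\ \zeta_{\alpha}(\theta)\right),
$$
which induces, by (\cite{DI} 2.1), a bijection
\begin{equation}\label{eqphi}
H^1(X,\Ox_X)\oplus H^0(X,\Omega^1)\xrightarrow{\sim}H^1_{\dR}(X).
\end{equation}
We extend $\zeta_{\alpha},$ $h_{\alpha\beta},$ $\varphi$ and the $p$-th power map $F:\Ox_X\ra\Ox_X$ by $A$-linearity.

The next proposition is the rank one case of the comparison theorem of Ogus and Vologodsky (\cite{OV} 2.27), written in terms of the exponential twisting of Lan, Sheng and Zuo \cite{LSZ}. We give a direct proof, because we need the comparison to be $A$-linear.
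\end{parag}

\begin{proposition}\label{propCartier}
Let $L$ be a line bundle on $X$ and $(u,\theta)\in\left(Z^1\oplus H^0(X,\Omega^1)\right)\otimes\mathfrak{a}.$ Equip $F^*L$ with its canonical connection. There is an isomorphism
$$
R\Gamma\left(X,(\Omega^{\bullet}\otimes L\otimes\op{Exp}(u),\ \theta\wedge)\right)\xrightarrow{\sim}R\Gamma\left(X,(\Omega^{\bullet}\otimes F^*L\otimes\op{Exp}(\varphi(u,\theta)),\ \nabla)\right)
$$
in the derived category of $k\otimes A$-modules, where $k$ acts on the right hand side through its Frobenius automorphism.
\end{proposition}

\begin{proof}
Let $E=L\otimes\op{Exp}(u),$ with generators $e_{\alpha}$ and relations $e_{\beta}=g_{\alpha\beta}e_{\alpha}.$ The module $E'=F^*L\otimes\op{Exp}(\varphi(u,\theta))$ then has generators $e'_{\alpha}$ such that
$$
e'_{\beta}=F(g_{\alpha\beta})\exp(h_{\alpha\beta}(\theta))e'_{\alpha},\qquad\nabla e'_{\alpha}=\zeta_{\alpha}(\theta)\otimes e'_{\alpha}.
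$$
Let $I=(\alpha_0,\hdots,\alpha_q)$ be a sequence of indices, $U_I$ the corresponding intersection and $\Delta^q=\op{Spec}\F_p[s_0,\hdots,s_q]/(s_0+\hdots+s_q-1).$ We write $\mathbf{d}$ for the differential on $\Delta^q\times U_I$ and $\boldsymbol{\nabla}$ for the connection on the pullback of $E'.$ For $\alpha\in I$ and a $1$-form $\eta$ on $U_I,$ set
$$
h_{\alpha,I}(\eta)=\sum_{j=0}^qs_jh_{\alpha\alpha_j}(\eta),\qquad\zeta_I(\eta)=\zeta_{\alpha}(\eta)+\mathbf{d}h_{\alpha,I}(\eta),\qquad e_{\alpha,I}=\exp(h_{\alpha,I}(\theta))e'_{\alpha}.
$$
We have $h_{\alpha,I}=h_{\alpha\beta}+h_{\beta,I}$ for $\alpha,\beta\in I.$ It follows that the closed form $\zeta_I(\eta)$ does not depend on $\alpha,$ and that
$$
e_{\beta,I}=F(g_{\alpha\beta})e_{\alpha,I},\qquad\boldsymbol{\nabla}e_{\alpha,I}=\zeta_I(\theta)\otimes e_{\alpha,I}.
$$
Hence the formula
$$
\Psi_I(f\,\eta_1\wedge\hdots\wedge\eta_i\otimes e_{\alpha})=F(f)\,\zeta_I(\eta_1)\wedge\hdots\wedge\zeta_I(\eta_i)\otimes e_{\alpha,I}
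$$
defines a morphism of complexes from $(\Omega^{\bullet}\otimes E,\theta\wedge)|_{U_I}$ to the de Rham complex of $\Delta^q\times U_I$ with coefficients in $E'.$ It does not depend on $\alpha,$ and its restriction to the face $s_j=0$ is the morphism attached to the sequence $I_j$ obtained by omitting $\alpha_j.$

Call \emph{weight} of a polynomial form on a simplex its total degree in the $s_j$ and the $\dd s_j.$ The integral of $s_1^{b_1}\cdots s_q^{b_q}\,\dd s_1\wedge\hdots\wedge \dd s_q$ over the real $q$-simplex is
$$
\frac{b_1!\cdots b_q!}{(b_1+\hdots+b_q+q)!}.
$$
So integration of forms of weight $<p$ is defined over $\Z_{(p)},$ hence over $\F_p,$ and it satisfies the Stokes formula. The values of $\Psi_I$ have weight at most $2d<p,$ since the exterior product and the exponential each contribute at most $d.$ We can therefore set $\psi_I=\int_{\Delta^q}\Psi_I,$ forms on $\Delta^q$ being written on the left. The Stokes formula gives
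$$
\psi_I(\theta\wedge\xi)=\sum_{j=0}^q(-1)^j\psi_{I_j}(\xi)+(-1)^q\nabla\psi_I(\xi),
$$
where the sum is absent if $q=0.$ In other words, $\psi=(\psi_I)$ is a morphism from $(\Omega^{\bullet}\otimes E,\theta\wedge)$ to the \v{C}ech resolution of $(\Omega^{\bullet}\otimes E',\nabla).$ It is $A$-linear, and $p$-linear over $k.$

Filter both complexes by the powers of $\mathfrak{a}.$ On the cohomology sheaves of the graded pieces, $\psi$ is given by its components with $q=0.$ It is thus the Cartier isomorphism $\Omega^i\otimes L\xrightarrow{\sim}\mathcal{H}^i(\Omega^{\bullet}\otimes F^*L)$ tensored with $\mathfrak{a}^j/\mathfrak{a}^{j+1}.$ The filtration is finite, so $\psi$ is a quasi-isomorphism.
\end{proof}

\section{Jump ideals}

\begin{parag}\label{gammadelta}
Keep the assumptions of \ref{setup}. Let $M$ be a line bundle of finite order prime to $p$ and let $1\le e\le d+1.$ We apply \ref{exp} with $A=\F_p[\lambda]/(\lambda^e)$ and $\mathfrak{a}=(\lambda).$ For $u\in H^1(X,\Ox_X),$ $\theta\in H^0(X,\Omega^1)$ and $v\in H^1_{\dR}(X),$ set
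\begin{align*}
\gamma^r_e(M,u,\theta)&=\dim_kH^r\left(X,(\Omega^{\bullet}\otimes M\otimes\op{Exp}(\lambda u),\ \lambda\theta\wedge)\right),\\
\delta^r_e(M,v)&=\dim_kH^r\left(X,(\Omega^{\bullet}\otimes M\otimes\op{Exp}(\lambda v),\ \nabla)\right),
\end{align*}
where $M$ carries the connection $\nabla_M.$ By \ref{propCartier} and \ref{natconn},
\begin{equation}\label{eqgd}
\gamma^r_e(M,u,\theta)=\delta^r_e(M^p,\varphi(u,\theta)).
\end{equation}
\end{parag}

\begin{parag}\label{family}
We now put these two functions in one family. Choose a basis $(\omega_i)$ of $H^0(X,\Omega^1),$ and cocycles $v_j=(u_j,\eta_j)\in Z^1_{\dR}$ such that the $u_j$ give a basis of $H^1(X,\Ox_X)$ \eqref{eqHodge}. Let $S=k[x,y]$ be the polynomial ring on variables $x_i$ and $y_j$ indexed by these bases, graded by the total degree. Let $t$ be a further variable. Applying \ref{exp} with $A=\F_p[x,y,t,\lambda]/(\lambda^e)$ and $\mathfrak{a}=(\lambda),$ we define
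$$
K(M)=R\Gamma\Big(X,\Big(\Omega^{\bullet}\otimes M\otimes\op{Exp}\Big(\lambda\sum_jy_jv_j\Big),\ \ t\nabla+\lambda\sum_ix_i\omega_i\wedge\Big)\Big).
$$
The differential has square zero because $\nabla$ is integrable and the $\omega_i$ are closed. It is $S[t]$-linear and the terms are vector bundles on $X\times\op{Spec}S[t].$ So $K(M)$ is a perfect complex of $S[t]$-modules whose formation commutes with base change.

Fix integers $r$ and $b$ and let $J(M)=J^r_b(K(M))\subset S[t]$ \eqref{jump}. We denote by $J_0(M)$ and $J_1(M)$ its images in $S$ under $t\mapsto0$ and $t\mapsto1.$ For a $k$-point $(x,y)$ of $\op{Spec}S,$ we have
\begin{equation}\label{eqloci}
\begin{aligned}
(x,y)\in V(J_0(M))&\iff\gamma^r_e\Big(M,\sum y_ju_j,\sum x_i\omega_i\Big)\ge b,\\
(x,y)\in V(J_1(M))&\iff\delta^r_e\Big(M,\sum x_i\omega_i+\sum y_jv_j\Big)\ge b.
\end{aligned}
\end{equation}
For a nonzero $f\in S,$ let $\op{in}(f)$ be the sum of its terms of highest degree in the variables $x.$ For a homogeneous ideal $I\subset S,$ let $\op{in}(I)$ be the vector space spanned by the $\op{in}(f),$ for $f\in I$ homogeneous. It is the graded space associated with the filtration of $I$ by the degree in $x.$ Hence, if a superscript $(m)$ denotes the part of total degree $m,$
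\begin{equation}\label{eqin}
\dim_k\op{in}(I)^{(m)}=\dim_kI^{(m)}.
\end{equation}
\end{parag}

\begin{lemma}\label{lemhomog}
The ideals $J_0(M)$ and $J_1(M)$ are homogeneous, the ideal $J_0(M)$ is also homogeneous for the degree in $x,$ and $J_0(M)\subset\op{in}(J_1(M)).$
\end{lemma}

\begin{proof}
Let $c\in k^{\times}.$ The pullback of $K(M)$ by $(x,y,t)\mapsto(cx,cy,t)$ is isomorphic to $K(M)$ over $S[t],$ through the substitution $\lambda\mapsto c\lambda.$ The pullback by $(x,y,t)\mapsto(cx,y,ct)$ multiplies the differential by $c,$ so it is isomorphic to $K(M)$ through multiplication by $c^i$ on $\Omega^i.$ Thus $J(M)$ is stable under both substitutions. As $k$ is infinite, $J(M)$ is spanned by elements which are homogeneous both in $(x,y)$ and in $(x,t).$ This gives the assertions on homogeneity.

Write such an element as $f=f_0+tf_1+t^2f_2+\hdots$ with $f_i\in S.$ If $f$ has degree $l$ in $(x,t),$ then $f_i$ has degree $l-i$ in $x.$ So $f|_{t=0}=f_0$ is either zero or equal to $\op{in}(f|_{t=1}).$
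\end{proof}

\begin{lemma}\label{lemHilb}
For all $m,$ we have $\dim_kJ_1(M^p)^{(m)}=\dim_kJ_0(M)^{(m)}.$
\end{lemma}

\begin{proof}
Let $\sigma$ be the automorphism of $S$ which is Frobenius on $k$ and fixes the variables. Apply \ref{propCartier} with $A=\F_p[x,y,\lambda]/(\lambda^e).$ It shows that the base change of $K(M)|_{t=0}$ by $\sigma$ is isomorphic to the de Rham cohomology complex of
$$
M^p\otimes\op{Exp}\Big(\lambda\sum_ix_i\varphi(0,\omega_i)+\lambda\sum_jy_j\varphi(u_j,0)\Big).
$$
By \eqref{eqphi}, the classes of the $\varphi(0,\omega_i)$ and $\varphi(u_j,0)$ form a basis of $H^1_{\dR}(X),$ and so do the classes of the $\omega_i$ and $v_j.$ This complex is therefore the base change of $K(M^p)|_{t=1}$ by an invertible $k$-linear substitution $g$ of the variables. Hence $\sigma(J_0(M))=g(J_1(M^p)).$ Both $\sigma$ and $g$ preserve the grading of $S$ and the dimension of subspaces.
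\end{proof}

\begin{proposition}\label{propin}
We have $J_0(M)=\op{in}(J_1(M)).$
\end{proposition}

\begin{proof}
By \ref{lemhomog}, \eqref{eqin} and \ref{lemHilb}, for all $m$ and all $i\ge1,$
$$
\dim J_0(M^{p^i})^{(m)}\le\dim\op{in}(J_1(M^{p^i}))^{(m)}=\dim J_1(M^{p^i})^{(m)}=\dim J_0(M^{p^{i-1}})^{(m)}.
$$
Choose $s\ge1$ such that $M^{p^s}\simeq M.$ The inequalities for $1\le i\le s$ form a cycle, so they are all equalities. The one for $i=s,$ together with the inclusion of \ref{lemhomog}, gives the result.
\end{proof}

\begin{corollary}\label{corgd}
For all $\omega\in H^0(X,\Omega^1),$ all $r$ and all $1\le e\le d+1,$ we have
$$
\delta^r_e(M,\omega)=\gamma^r_e(M,0,\omega).
$$
\end{corollary}

\begin{proof}
Let $f\in S$ be nonzero and homogeneous of degree $m.$ Then $f(x,0)$ is the part of $f$ of degree $m$ in $x.$ If it is nonzero, it equals $\op{in}(f).$ If it is zero, every term of $\op{in}(f)$ involves some $y_j.$ In both cases, $\op{in}(f)(x,0)=f(x,0).$ By \ref{propin}, the ideals $J_0(M)$ and $J_1(M)$ thus have the same image in $S/(y).$ This holds for every $b,$ and we conclude by \eqref{eqloci}.
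\end{proof}

\begin{corollary}\label{corFrob}
If $\omega\in H^0(X,\Omega^1)$ satisfies $C(\omega)=\omega,$ then $\gamma^r_e(M^p,0,\omega)=\gamma^r_e(M,0,\omega)$ for all $r$ and all $1\le e\le d+1.$
\end{corollary}

\begin{proof}
By \eqref{eqphi}, the class of $\omega$ is $\varphi(u,\theta)$ for some $(u,\theta).$ Then $\zeta_{\alpha}(\theta)-\omega$ is exact on $U_{\alpha},$ so $\theta=C(\omega)=\omega.$ By \ref{lemhomog}, the closed set $V(J_0(M))$ is stable under $(x,y)\mapsto(x,cy)$ for $c\in k^{\times},$ hence also for $c=0.$ Using \ref{corgd} and \eqref{eqgd}, we get
$$
\gamma^r_e(M^p,0,\omega)=\delta^r_e(M^p,\omega)=\gamma^r_e(M,u,\omega)\le\gamma^r_e(M,0,\omega).
$$
Applying this to $M,M^p,\hdots,M^{p^{s-1}},$ where $M^{p^s}\simeq M,$ we obtain equality.
\end{proof}

\section{Twisted de Rham cohomology}

\begin{parag}\label{minimal}
Keep the assumptions of \ref{gammadelta} and fix $\omega\in H^0(X,\Omega^1).$ The variable $\lambda$ is no longer assumed to be nilpotent. Consider
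$$
R\Gamma\left(X,(\Omega^{\bullet}\otimes M\otimes_kk[t,\lambda],\ t\nabla_M+\lambda\omega\wedge)\right).
$$
Give $t$ and $\lambda$ the degree $1$ and $\Omega^i$ the degree $-i.$ This is then a perfect complex of graded $k[t,\lambda]$-modules, so it has a minimal graded free model $(G^{\bullet},\partial).$ Reducing modulo $(t,\lambda),$ we see that $G^r$ has exactly $\dim H^{r-i}(X,\Omega^i\otimes M)$ generators of degree $-i.$ In homogeneous bases, $\partial^r$ is a matrix $\partial^r(t,\lambda)$ whose entry from a generator of degree $-i$ to a generator of degree $-i'$ is homogeneous of degree
\begin{equation}\label{eqdeg}
i'-i\le d.
\end{equation}
A minor of $\partial^r(t,\lambda)$ is homogeneous, of degree the sum of the $i'$ over its rows minus the sum of the $i$ over its columns.
\end{parag}

\begin{parag}\label{exponents}
For a matrix $Q$ over $k[\lambda],$ we call \emph{exponents} of $Q$ the valuations $e_1\le e_2\le\hdots$ of its nonzero elementary divisors over $k[[\lambda]].$ The least $\lambda$-adic valuation of a minor of size $l$ is $e_1+\hdots+e_l.$ The rank over $k$ of the map defined by $Q$ modulo $\lambda^e$ is
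\begin{equation}\label{eqrank}
\sum_j\max(e-e_j,0).
\end{equation}
The entries of $\partial^r(0,\lambda)$ are monomials. Taking repeatedly as a pivot a nonzero entry of least degree, we can diagonalize this matrix by homogeneous changes of bases. So, by \eqref{eqdeg}, all the exponents of $\partial^r(0,\lambda)$ are at most $d.$ Their number is the rank of $\partial^r(0,1).$ It follows from \eqref{eqrank} that
\begin{equation}\label{eqkappa}
\kappa^r(M,\omega)=\gamma^r_{d+1}(M,0,\omega)-\gamma^r_d(M,0,\omega).
\end{equation}
\end{parag}

\begin{theorem}\label{thmtwisted}
Let $X$ be as in \ref{setup}, $M$ a line bundle of finite order prime to $p$ and $\omega\in H^0(X,\Omega^1).$ Then, for all $r,$
$$
\dim_kH^r\left(X,(\Omega^{\bullet}\otimes M,\ \nabla_M+\omega\wedge)\right)=\kappa^r(M,\omega).
$$
\end{theorem}

\begin{proof}
The two sides are computed by the fibers of $G^{\bullet}$ at $(t,\lambda)=(1,1)$ and $(0,1).$ So we have to show that $\partial^r(1,1)$ and $\partial^r(0,1)$ have the same rank for all $r.$

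Let $1\le e\le d+1.$ The bounded complexes $G^{\bullet}/(t-1,\lambda^e)$ and $G^{\bullet}/(t,\lambda^e)$ have terms of the same dimension over $k.$ Their cohomology groups have dimensions $\delta^r_e(M,\omega)$ and $\gamma^r_e(M,0,\omega),$ which are equal by \ref{corgd}. By induction on $r,$ their differentials have the same rank over $k.$ By \eqref{eqrank}, the matrices $\partial^r(1,\lambda)$ and $\partial^r(0,\lambda)$ have the same exponents $\le d,$ counted with multiplicity.

Let $\rho$ be the rank of $\partial^r(0,1)$ and $s$ the sum of the exponents of $\partial^r(0,\lambda).$ All these exponents are at most $d$ \eqref{exponents}. So the first $\rho$ exponents of $\partial^r(1,\lambda)$ have sum $s,$ and the others, if any, are at least $d+1.$ Therefore:
\begin{enumerate}
\item every minor of size $\rho$ of $\partial^r(1,\lambda)$ is divisible by $\lambda^s;$
\item every minor of size $\rho+1$ of $\partial^r(1,\lambda)$ is divisible by $\lambda^{s+d+1}.$
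\end{enumerate}
The minors of $\partial^r(0,\lambda)$ are monomials. Hence there is a minor $P(t,\lambda)$ of size $\rho$ of $\partial^r(t,\lambda)$ such that $P(0,\lambda)=c\lambda^s$ with $c\in k^{\times}$ (if $\rho=0,$ we take $P=1$). It is homogeneous of degree $s,$ so (1) forces $P(1,\lambda)=c\lambda^s.$ In particular, $P(1,1)\neq0.$

Let $P'$ be a minor obtained from $P$ by adding one row and one column. By \eqref{eqdeg}, it is homogeneous of degree at most $s+d,$ so (2) forces $P'=0.$ Thus $\partial^r(1,1)$ has a nonzero minor of size $\rho$ all of whose bordering minors vanish. Its rank is therefore $\rho.$
\end{proof}

\begin{parag}\label{omegaN}
Let $N$ be a line bundle on $X$ with an isomorphism $F^*N\simeq\Ox_X.$ If $e_{\alpha}$ generates $N$ over $U_{\alpha},$ then $F^*e_{\alpha}$ corresponds to a unit $g_{\alpha},$ and $g_{\beta}/g_{\alpha}$ is a $p$-th power. So the forms $-\op{dlog}g_{\alpha}$ glue to a global form $\omega_N,$ which depends only on $N.$ The canonical connection on $F^*N$ corresponds to $\dd+\omega_N,$ and we have
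$$
C(\omega_N)=\omega_N,\qquad\omega_{N^a}=a\omega_N.
$$
If $L^n\simeq\Ox_X$ and $p^2\nmid n,$ we can write $L=M\otimes N,$ uniquely up to isomorphism, with $M^{n'}\simeq\Ox_X$ and $N^p\simeq\Ox_X.$
\end{parag}

\begin{theorem}\label{thmorderp}
Let $X$ be as in \ref{setup} and let $L=M\otimes N$ be as in \ref{omegaN}. Then, for all $r,$
$$
h^r(L)=\kappa^r(M,\omega_N),
$$
and $h^r(L^a)=h^r(L)$ for all $a\in D_n.$
\end{theorem}

\begin{proof}
By \ref{propCartier} with $A=\F_p,$ the number $h^r(L)$ is the dimension of the $r$-th de Rham cohomology group of $F^*L$ with its canonical connection. This module with connection is $(M^p,\nabla_{M^p}+\omega_N).$ Hence $h^r(L)=\kappa^r(M^p,\omega_N)$ by \ref{thmtwisted}. By \ref{corFrob} and \eqref{eqkappa}, the number $\kappa^r(M^{p^j},\omega_N)$ does not depend on $j\ge0.$ This proves the first assertion.

Let $a$ be an integer whose class lies in $D_n.$ Then $M^a\simeq M^{p^j}$ for some $j.$ Moreover, either $p\nmid a,$ or $p\nmid n,$ in which case $\omega_N=0.$ In both cases,
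\begin{equation*}
h^r(L^a)=\kappa^r(M^{p^j},a\omega_N)=\kappa^r(M^{p^j},\omega_N)=h^r(L).\qedhere
\end{equation*}
\end{proof}

\begin{corollary}
Keep the hypotheses of \ref{thmorderp} and let $z$ be the dimension of the zero locus of $\omega_N,$ with $z=-1$ if this locus is empty. Then
$$
H^j(X,\Omega^i\otimes L)=0\qquad\text{for }|i+j-d|>z.
$$
\end{corollary}

\begin{proof}
The complex $(\Omega^{\bullet}\otimes M,\omega_N\wedge)$ is a Koszul complex. Its cohomology sheaves are supported on the zero locus of $\omega_N$ and, since $X$ is smooth, they vanish outside the degrees $[d-z,d].$ So $\kappa^r(M,\omega_N)=0$ unless $d-z\le r\le d+z.$
\end{proof}

\section{Torsion line bundles over the Witt vectors}

\begin{parag}\label{setupW}
In this section, $\frakX$ is a smooth proper $p$-adic formal $W$-scheme of relative dimension $d,$ with $p>2d+1,$ and $\calL$ is a line bundle on $\frakX$ equipped with an isomorphism $\calL^n\simeq\Ox_{\frakX}.$ We denote the special fiber by $(X,L).$

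Let $\mathbf{C}$ be the completion of an algebraic closure of $W[1/p],$ let $V$ be its valuation ring and let $\mathfrak{m}$ be the maximal ideal of $V.$ We normalize the valuation so that $p$ has valuation $1.$ Then $\pi=\zeta_p-1$ has valuation $1/(p-1).$ A morphism of $V$-modules is an \emph{almost isomorphism} if its kernel and cokernel are killed by $\mathfrak{m}.$ Let $\frakX_V$ be the base change of $\frakX$ to $V,$ let $\mathcal{X}$ be its adic generic fiber and let $\nu$ be the natural morphism from the pro-\'etale site of $\mathcal{X},$ ringed by $\widehat{\Ox}^+,$ to $\frakX_V.$ We still denote by $\calL$ the pullback of $\calL$ to $\frakX_V.$
\end{parag}

\begin{parag}\label{BMS}
Set $\mathcal{Q}=\tau_{\le d}R\nu_*\widehat{\Ox}^+$ and $\widetilde{\Omega}=L\eta_{\pi}R\nu_*\widehat{\Ox}^+.$ We use the following two facts, which hold in the derived category of $\Ox_{\frakX_V}$-modules.
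\begin{enumerate}
\item After trivializing the Breuil--Kisin twists, there is an isomorphism
$$
\widetilde{\Omega}\simeq\bigoplus_{i=0}^d\Omega^i_{\frakX_V/V}[-i].
$$
Indeed, the cohomology sheaves of $\widetilde{\Omega}$ are the $\Omega^i_{\frakX_V/V},$ compatibly with products (\cite{BMS} 8.3). The truncation $\tau_{\le1}\widetilde{\Omega}$ splits because $\frakX_V$ comes from $W$ and hence lifts to $A_{\mathrm{inf}}$ (\cite{BMS} 8.4 and 8.15). As $d<p,$ antisymmetrized products give the decomposition; see (\cite{Min} \S4).
\item There are morphisms $\widetilde{\Omega}\ra\mathcal{Q}$ and $\mathcal{Q}\ra\widetilde{\Omega}$ whose composition, in either order, is multiplication by $\pi^d.$ This is (\cite{BMS} 6.9) applied to $\mathcal{Q},$ which is concentrated in degrees $[0,d],$ has no $\pi$-torsion in degree $0$ and satisfies $L\eta_{\pi}\mathcal{Q}=\widetilde{\Omega}.$
\end{enumerate}
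For an integer $a$ and for $r\le d-1,$ set
$$
P^r_a=H^r\left(\frakX_V,\widetilde{\Omega}\otimes^L\calL^a/p\right),\qquad T^r_a=H^r\left(\mathcal{X},\nu^*\calL^a/p\right).
$$
The reduction of $\frakX_V$ modulo $p$ is $X\otimes_kV/p.$ So, by (1), $P^r_a$ is a free $V/p$-module of rank $h^r(L^a).$ The cone of $\mathcal{Q}\otimes^L\calL^a/p\ra R\nu_*(\nu^*\calL^a/p)$ is concentrated in degrees $\ge d,$ so this morphism induces an isomorphism on $H^r(\frakX_V,-)$ for $r\le d-1.$ By (2), we obtain $V$-linear maps
\begin{equation}\label{eqPT}
P^r_a\ra T^r_a,\qquad T^r_a\ra P^r_a
\end{equation}
whose composition, in either order, is multiplication by $\pi^d.$
\end{parag}

\begin{lemma}\label{lemGalois}
Let $a\in D_n,$ $r\le d-1$ and $\varepsilon\in\mathfrak{m}.$ There exist $V$-linear maps $T^r_1\ra T^r_a$ and $T^r_a\ra T^r_1$ whose composition, in either order, is multiplication by $\varepsilon^4.$
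\end{lemma}

\begin{proof}
Let $\Lambda=\Z_p[\mu_n]\subset V.$ The sections $s$ of $\calL$ such that $s^n=1$ form a $\mu_n$-torsor, which is \'etale over $\mathcal{X}.$ For $b\in\Z,$ let $\LL_b$ be the local system of free $\Lambda/p$-modules of rank one attached to this torsor and to the character $\zeta\mapsto\zeta^b.$ A local section $s$ of the torsor generates $\nu^*\calL$ as an $\widehat{\Ox}^+$-module, since an $n$-th root of a unit of $\Ox^+$ is a unit of $\Ox^+.$ Hence
$$
\LL_b\otimes_{\Lambda}\Ox^+\simeq\nu^*\calL^b/p.
$$
By the primitive comparison theorem, in the form \ref{lemprim} below, we get almost isomorphisms
\begin{equation}\label{eqalmost}
H^r(\mathcal{X}_{\text{\'et}},\LL_b)\otimes_{\Lambda}V\ra T^r_b.
\end{equation}
As $a\in D_n,$ there is an automorphism $\tau$ of the discrete valuation ring $\Lambda$ such that $\tau(\zeta)=\zeta^a$ for all $\zeta\in\mu_n.$ It induces a $\tau$-semilinear isomorphism $\LL_1\xrightarrow{\sim}\LL_a.$ The finite $\Lambda$-modules $H^r(\mathcal{X}_{\text{\'et}},\LL_1)$ and $H^r(\mathcal{X}_{\text{\'et}},\LL_a)$ thus have the same elementary divisors, so they are isomorphic. Finally, if $f$ is an almost isomorphism, there is a map $g$ in the opposite direction such that $fg$ and $gf$ are multiplication by $\varepsilon^2.$ We apply this to \eqref{eqalmost} for $b=1$ and $b=a.$
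\end{proof}

\begin{lemma}\label{lemfactor}
Let $c\in V$ have valuation $<1.$ If multiplication by $c$ on $(V/p)^h$ factors through $(V/p)^{h'},$ then $h\le h'.$
\end{lemma}

\begin{proof}
Let $B$ be the image of $(V/p)^h$ in $(V/p)^{h'}.$ Its inverse image in $V^{h'}$ is finitely generated and torsion free, hence free of rank at most $h'.$ So $B$ is generated by $h'$ elements. On the other hand, $B$ surjects onto $c(V/p)^h\simeq(V/pc^{-1}V)^h,$ which cannot be generated by fewer than $h$ elements since $pc^{-1}\in\mathfrak{m}.$
\end{proof}

\begin{theorem}\label{thmWitt}
Under the assumptions of \ref{setupW}, we have $h^r(L^a)=h^r(L)$ for all $r$ and all $a\in D_n.$
\end{theorem}

\begin{proof}
Suppose first that $r\le d-1.$ The element $\pi^{2d}$ has valuation $2d/(p-1)<1,$ so we can choose $\varepsilon\in\mathfrak{m}$ such that $c=\varepsilon^4\pi^{2d}$ has valuation $<1.$ By \eqref{eqPT} and \ref{lemGalois}, we have maps
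$$
P^r_1\ra T^r_1\ra T^r_a\ra P^r_a,\qquad P^r_a\ra T^r_a\ra T^r_1\ra P^r_1
$$
whose composition, in either order, is multiplication by $c.$ By \ref{lemfactor}, the free $V/p$-modules $P^r_1$ and $P^r_a$ have the same rank. This is the desired equality.

Serre duality gives $h^r(L^b)=h^{2d-r}(L^{-b})$ for all $b.$ So the case $r\ge d+1$ follows from the previous one applied to $\calL^{-1}.$ Finally, the function $b\mapsto\chi(X,\Omega^i\otimes L^b)$ is polynomial and periodic, hence constant. It follows that $\sum_r(-1)^rh^r(L^b)$ does not depend on $b,$ which gives the case $r=d.$
\end{proof}

\appendix

\section{Appendix: primitive comparison with coefficients}

We keep the notations of \ref{setupW}. Scholze's primitive comparison theorem (\cite{Sch} 5.1) states that, for an $\F_p$-local system $\LL$ on $\mathcal{X}_{\text{\'et}},$ the groups $H^r(\mathcal{X}_{\text{\'et}},\LL)$ are finite and the maps
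$$
H^r(\mathcal{X}_{\text{\'et}},\LL)\otimes_{\F_p}V/p\ra H^r(\mathcal{X}_{\text{\'et}},\LL\otimes_{\F_p}\Ox^+/p)
$$
are almost isomorphisms. We deduce from it the variant used in \ref{lemGalois}. Recall that $\widehat{\Ox}^+/p=\Ox^+/p,$ and that an \'etale sheaf has the same \'etale and pro-\'etale cohomology (\cite{Sch} 4.2 and 3.17).

\begin{lemma}\label{lemprim}
Let $\Lambda\subset V$ be the ring of integers of a finite extension of $\Q_p$ and let $\LL$ be a local system of finite $\Lambda$-modules on $\mathcal{X}_{\text{\'et}}.$ Then the groups $H^r(\mathcal{X}_{\text{\'et}},\LL)$ are finite and the maps
$$
H^r(\mathcal{X}_{\text{\'et}},\LL)\otimes_{\Lambda}V\ra H^r(\mathcal{X}_{\text{\'et}},\LL\otimes_{\Lambda}\Ox^+)
$$
are almost isomorphisms.
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer of $\Lambda.$ Since $V$ and $\Ox^+$ are flat over $\Lambda,$ we may suppose, by d\'evissage, that $\varpi\LL=0.$ Finiteness is then part of Scholze's theorem. For $c\in V$ dividing $p,$ let $Z(c)$ be the cone of
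$$
R\Gamma(\mathcal{X}_{\text{\'et}},\LL)\otimes_{\F_p}V/c\ra R\Gamma(\mathcal{X}_{\text{\'et}},\LL\otimes_{\F_p}\Ox^+/c).
$$
We have distinguished triangles
$$
Z(\varpi)\ra Z(p)\ra Z(p/\varpi),\qquad Z(p/\varpi)\ra Z(p)\ra Z(\varpi),
$$
and the cohomology of $Z(p)$ is killed by $\mathfrak{m}.$ The boundary maps thus give almost isomorphisms $H^r(Z(\varpi))\ra H^{r+2}(Z(\varpi))$ for all $r.$ As $Z(\varpi)$ is bounded below, its cohomology is killed by $\mathfrak{m}.$

The field $\Lambda/\varpi$ is separable over $\F_p,$ so the multiplication map $\Lambda/\varpi\otimes_{\F_p}V/\varpi\ra V/\varpi$ is the projection onto a direct factor. The map of the lemma is therefore a direct summand of the map induced on $H^r$ by the morphism whose cone is $Z(\varpi).$ The result follows.
\end{proof}

\end{document}
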